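\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lat}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ol}{\mathfrak{o}}
\newcommand{\db}{\mathbf{b}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newenvironment{pr}{\noindent{\it Proof:}}{\hfill$\Box$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\begin{document}
\title{Harish-Chandra modules of $p$-adic Banach space representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension $L/\Q_p$, and let $V$ be an admissible $p$-adic Banach space representation of $G$ with an infinitesimal character. We show that the vectors of $V$ which are finite under a compact open subgroup form a representation of finite length. In particular this holds for the locally algebraic vectors. The higher smooth vectors of $V$ also have finite length, and for these an infinitesimal character at a single embedding of $L$ suffices. There is no restriction on $G$, $L$ or $p$. As an application we bound the depth of locally algebraic vectors in $p$-adic families.
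\end{abstract}

\section{Introduction}

The theory of Schneider and Teitelbaum ([ST1], [ST2]) attaches to an admissible Banach space representation $V$ of a $p$-adic Lie group $G$ its space $V_{an}$ of locally $\Q_p$-analytic vectors. The Lie algebra $\g$ acts on this space. Schmidt [Sch] showed that taking locally $L$-analytic or smooth vectors in $V_{an}$ is the first term of a $\delta$-functor with admissible values. The higher smooth vectors $H^i(\g,V_{an}\otimes W)$, with $W$ algebraic, link $V$ to the smooth representations of the classical Langlands programme. An admissible smooth representation can have infinitely many constituents, however, so one wants to know when this link produces a finite amount of classical data.

For real reductive groups the corresponding question is answered by a theorem of Harish-Chandra. In an admissible representation with an infinitesimal character, the vectors that are finite under a maximal compact subgroup form a module of finite length. Dospinescu, Pa\v{s}k\=unas and Schraen asked whether an infinitesimal character forces finite length in the $p$-adic case too ([DPS1], Introduction). Locally algebraic vectors are a basic obstacle here. The Lie algebra acts trivially on every smooth representation, so the hypothesis seems to say nothing about them. For the compact group $GL_2(\Z_p)$ they can indeed have infinite length.

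Earlier work concerns forms of $GL_2$. Unitary representations of $GL_2(\Q_p)$ are treated in [DPS2]. For the quaternion algebra over $\Q_p$, finiteness is proved for classes of representations coming from Scholze's functor in [Pa], [HW] and [LW]. The closest result is due to P.~Ding [Di], building on Sorgdrager [So]. He proves that $V_{an}$ itself has finite length for $GL_2(L)$ and its inner form, provided that $p>2$ or $L=\Q_p$.

Now let $G$ be the group of $L$-points of an arbitrary connected reductive group. Let $V$ be an admissible Banach space representation of $G$ over a finite extension $K/\Q_p$, not necessarily unitary. Its {\it Harish-Chandra module} $V_{fin}$ consists of the vectors whose orbit under a compact open subgroup spans a finite dimensional space. It contains the locally algebraic vectors. Our first main result (Thm.~\ref{HC}) is the following.
\begin{quote}{\it
If the centre of $U(K\otimes_{\Q_p}\g)$ acts on $V_{an}$ through a finite dimensional algebra, then $V_{fin}$ has finite length.}
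\end{quote}
For the higher smooth vectors much less is needed. Given an embedding $\sigma:L\to K$, put $\g_\sigma:=K\otimes_{L,\sigma}\g$. Our second main result (Thm.~\ref{main}) is the following.
\begin{quote}{\it
Suppose that, for one $\sigma$, the centre of $U(\g_\sigma)$ acts on $V_{an}$ through a finite dimensional algebra. Then $H^i(\g,V_{an}\otimes W)$ has finite length for all $i$ and all finite dimensional representations $W$.}
\end{quote}
The proof bounds the depth of all smooth constituents, and the bound survives congruences. A representation congruent to $V$ modulo an element of valuation $\epsilon$ has only locally algebraic constituents of depth at most $C+\log_p(1/\epsilon)$, whatever their weight (Thm.~\ref{uniform}). This is optimal up to the constant $C$.

These results come from a microlocal statement valid for every $p$-adic Lie group (Thm.~\ref{micro}). Suppose that $u\in U(K\otimes\g)$ annihilates $V_{an}$, or merely acts continuously for the Banach norm. Then the characters of deep congruence subgroups which occur in smooth subquotients of $V_{an}$ avoid every direction $\xi\in\g^*$ at which the leading term of $u$ is nonzero. To prove this we pass to an open subgroup whose shape depends on $\xi$, so that the principal symbol of $u$ becomes a power of a single variable. We read off this relation at one radius of the distribution algebra and carry it to the reduction of $V$ modulo $p$. We then apply it at the radii where the roots of unity lie.

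The transport of symbols to the reduction modulo $p$ goes back to [ST2] and [AW], and is applied to Casimir elements in [DPS2] and [So]. The use of this reduction to control characters of finite order is familiar from Monsky's work [Mo] in the commutative case. The final step, from nilpotent characters to bounded depth, is the classical contraction argument of Howe ([Ho], cf.\ also [HC], [MP]).

We do not prove that all of $V_{an}$ has finite length. The method says nothing about constituents whose Lie algebra cohomology with finite dimensional coefficients vanishes. Nor does it bound how often a locally algebraic constituent can recur between constituents that are not locally algebraic.

\medskip
\noindent{\it Notations.} We normalize $|p|=p^{-1}$. The field $K$ has valuation ring $\ol$, uniformizer $\varpi$, residue field $k$ and algebraic closure $\bar K$. Groups and Lie algebras are viewed over $\Q_p$ unless stated otherwise. Before section 5, $G$ is any $p$-adic Lie group, with Lie algebra $\g$ of dimension $d$. We write $\g_K:=K\otimes_{\Q_p}\g$ and $\g^*:=\Hom_{\Q_p}(\g,\Q_p)$. Continuous duals $V'$ carry the contragredient action. Subquotients of locally analytic representations are formed with closed invariant subspaces.

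\section{Distribution algebras}

We first collect the facts that we need about distribution algebras and admissible representations.

Call a $\Z_p$-lattice $\h\subseteq\g$ {\it small} if $[\h,\h]\subseteq p^2\h$ and the exponential map identifies $\h$, with the Campbell--Hausdorff product, with an open subgroup $H\subseteq G$. Any lattice becomes small after multiplication by a high power of $p$. The group $H$ is uniform, and $H_j:=\exp(p^j\h)$ is normal in $H$ ([DDMS], Ch.~4 and 9).

Choose a basis $x_1,\dots,x_d$ of $\h$. Put $h_i:=\exp x_i$, $b_i:=h_i-1$ and $\db^\alpha:=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. The elements of $\Lambda:=\ol[[H]]$ are the series $\sum d_\alpha\db^\alpha$ with $d_\alpha\in\ol$. Let $\m$ be the maximal ideal of $\bar\Lambda:=k[[H]]$. Then $\m^t$ consists of the series with no terms of degree $<t$, and
\[\gr\bar\Lambda=k[X_1,\dots,X_d]=:k[X],\]
where $X_i$ is the class of $b_i$ ([DDMS], Ch.~7). We set $\m^t:=\bar\Lambda$ for $t\le0$.

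The letter $r$ always denotes an element of $p^\Q$ with $p^{-1}<r<1$. Let $D_r$ be the completion of the distribution algebra $D:=D(H,K)$ for the norm
\[\Big\|\sum d_\alpha\db^\alpha\Big\|_r:=\sup_\alpha|d_\alpha|r^{|\alpha|}.\]
We filter $K$, $D_r$ and $D_r^s$ by their norms, taking the maximum norm on $D_r^s$. The class of a nonzero element in the associated graded object is its {\it principal symbol}.

\begin{theo}{\bf (Schneider--Teitelbaum)}\label{ST1}
The norm $\|.\|_r$ is multiplicative. The Banach algebra $D_r$ is noetherian and flat over $D$. Its graded ring is the commutative polynomial ring $\gr K\otimes_kk[X]$, where $X_i$ is the principal symbol of $b_i$.
\end{theo}

See [ST2], Thm.~4.5, Thm.~4.10 and Remark 3.2. In particular, submodules of finitely generated $D_r$-modules are closed. The nonzero values of $\|.\|_r$ form the discrete group $|K^\times|r^\Z$. Since the graded ring is commutative, there is therefore $\delta=\delta(r,K)<1$ with
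\begin{equation}\label{comm}
\|\lambda\mu-\mu\lambda\|_r\le\delta\,\|\lambda\|_r\|\mu\|_r\qquad(\lambda,\mu\in D_r).
\end{equation}

The embedding $U(\g_K)\subseteq D$ sends $x_i$ to $\log(1+b_i)$. Hence
\[\|x_i\|_r=c_r:=\max_{t\ge1}r^t/|t|,\]
and $c_r\to\infty$ as $r\to1$. Put
\[r_j:=p^{-1/(p^j(p-1))}\qquad(j\ge0).\]
This is $|\zeta-1|$ for a root of unity $\zeta$ of order $p^{j+1}$. If $r$ is none of the $r_j$, the maximum defining $c_r$ is attained at a single $t=t(r)$. The principal symbol of $x_i$ is then $X_i^{t(r)}$, up to a unit of $\gr K$.

A Banach space representation $V$ is {\it admissible} if $V'$ is finitely generated over $\Lambda[1/p]$.

\begin{theo}{\bf (Schneider--Teitelbaum)}\label{ST2}
{\rm (i)} Admissible locally analytic representations form an abelian category, in which the subobjects are the closed invariant subspaces. Passage to the dual is an exact functor to $D$-modules.

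{\rm (ii)} An admissible locally analytic representation $\pi$ is smooth if and only if $\g$ acts trivially on it. In that case the invariants of $\pi$ under any compact open subgroup are finite dimensional.

{\rm (iii)} Let $V$ be an admissible Banach space representation. Then $V_{an}$ is admissible and dense in $V$, and restriction of functionals gives an isomorphism $D\otimes_{\Lambda[1/p]}V'\simeq(V_{an})'$.
\end{theo}

See [ST2], \S6 and Thm.~7.1.

The next lemma compares principal symbols with reduction modulo $\varpi$. It is a form of [So], Prop.~5.1, which extends a result of [ST2]. We include a direct proof.

\begin{lem}\label{basis}
Let $R\subseteq\Lambda^s$ be a submodule such that $\Lambda^s/R$ has no $p$-torsion. Let $\bar R$ be its image in $\bar\Lambda^s$, and let $\gr\bar R\subseteq k[X]^s$ be the module spanned by the lowest order terms of elements of $\bar R$. For all $r$ close enough to $1$, the principal symbol of every nonzero element of $D_rR\subseteq D_r^s$ lies in $\gr K\otimes_k\gr\bar R$.
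\end{lem}

\begin{pr}
By hypothesis $R\cap\varpi\Lambda^s=\varpi R$, so $\bar R=R/\varpi R$. Choose $\rho_1,\dots,\rho_l\in R$ whose reductions have lowest order terms $f_1,\dots,f_l$ generating $\gr\bar R$. Let $a_i$ be the degree of $f_i$. Choose finitely many homogeneous generators $(g_{ji})_i$ of the module of relations among the $f_i$, with $g_{ji}$ of degree $a'_j-a_i$.

Since $\bar\Lambda$ is complete, successive approximation gives
\[\bar R\cap\m^t\bar\Lambda^s=\sum_i\m^{t-a_i}\bar\rho_i\qquad\text{for all }t.\]
In particular the $\rho_i$ generate $R$, by Nakayama's lemma. Applying the same equality with $t=a'_j+1$, we see that each $(g_{ji})_i$ lifts to a relation $\sum_i\bar\gamma_{ji}\bar\rho_i=0$, where $\bar\gamma_{ji}\in\m^{a'_j-a_i}$ has class $g_{ji}$. Lift $\bar\gamma_{ji}$ to $\gamma_{ji}\in\Lambda$. Then $\sum_i\gamma_{ji}\rho_i\in\varpi R$. After changing the $\gamma_{ji}$ by multiples of $\varpi$, we may assume
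\begin{equation}\label{syz}
\sum_i\gamma_{ji}\rho_i=0.
\end{equation}

Let $A$ be an upper bound for the $a_i$ and the $a'_j$, and assume $r^A>|\varpi|$. Then $\|\rho_i\|_r=r^{a_i}$, and the principal symbol of $\rho_i$ is $f_i$. Likewise $\|\gamma_{ji}\|_r\le r^{a'_j-a_i}$, and the class of $\gamma_{ji}$ in the graded piece of that norm is $g_{ji}$.

Now let $0\ne\rho=\sum_i\lambda_i\rho_i$ with $\lambda_i\in D_r$. Put
\[w:=\max_i\|\lambda_i\|_rr^{a_i}\ge\|\rho\|_r.\]
If $w=\|\rho\|_r$, the principal symbol of $\rho$ is a combination of the $f_i$, as required. Otherwise the classes of the $\lambda_i$ in the graded pieces of norm $wr^{-a_i}$ form a homogeneous relation among the $f_i$ over $\gr K\otimes_kk[X]$. This ring is flat over $k[X]$, so the relation is a homogeneous combination of the $(g_{ji})_i$. Lift its coefficients to $\mu_j\in D_r$ with $\|\mu_j\|_r\le wr^{-a'_j}$. Replacing $\lambda_i$ by $\lambda_i-\sum_j\mu_j\gamma_{ji}$ leaves $\rho$ unchanged, by (\ref{syz}), and decreases $w$. By discreteness we reach $w=\|\rho\|_r$ after finitely many steps.
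\end{pr}

\section{Bounded differential operators}

Let $V$ be an admissible Banach space representation of $G$. We {\bf fix} a compact open subgroup $G^\circ\subseteq G$ and a {\it lattice} $M\subseteq V'$, that is, a finitely generated $\ol[[G^\circ]]$-submodule which spans $V'$ over $K$. Put $\bar M:=M/\varpi M$.

An element $u\in U(\g_K)$ of order $m$ has a leading term $P_u\in S^m(\g_K)$. We regard $P_u$ as a $K$-valued polynomial function on $\g^*$. We call $u$ {\it bounded on $V$} if it acts on $V_{an}$ continuously for the norm of $V$. For example, any element that annihilates $V_{an}$ is bounded.

In this section $\h$ is a small lattice with $H\subseteq G^\circ$, and we keep the notation of section 2.

\begin{prop}\label{modp}
Suppose that $u$ is bounded on $V$, has order $m\ge1$, and has leading term
\[P_u=x_1^m+\sum_{|\alpha|=m,\ \alpha_1<m}c_\alpha x^\alpha\qquad\text{with all }|c_\alpha|<1.\]
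Then there is $N\ge1$ such that
\begin{equation}\label{star}
b_1^N\bar M\subseteq\m^{N+1}\bar M.
\end{equation}
\end{prop}

\begin{pr}
Choose generators $m_1,\dots,m_s$ of $M$ over $\Lambda$. Write $M=\Lambda^s/R$, with the standard basis vector $e_j$ mapping to $m_j$. Let $u'$ be $(-1)^m$ times the image of $u$ under the principal anti-automorphism of $U(\g_K)$. Then $P_{u'}=P_u$.

The functional $u'm_j=\pm m_j\circ u$ on $V_{an}$ is continuous for the Banach norm, so it comes from $V'$. Thus $u'm_j=\sum_i\mu_{ji}m_i$ in $(V_{an})'$, with $\mu_{ji}\in\Lambda[1/p]$. By Thm.~\ref{ST2}(iii),
\[\rho_j:=u'e_j-\sum_i\mu_{ji}e_i\]
lies in $D_rR$ for every $r$.

As $r\to1$, the norms $\|\mu_{ji}\|_r$ stay bounded, and the terms of $u'$ of order $<m$ have norm $O(c_r^{m-1})$. The terms of order $m$ other than $x_1^m$ have norm $<c_r^m$. Hence
\[\|\rho_j-x_1^me_j\|_r<c_r^m\]
for $r$ close to $1$. Choose such an $r$, different from $r_0,r_1,\dots$, for which Lem.~\ref{basis} applies. Put $N:=m\,t(r)$.

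The principal symbol of $\rho_j$ is $X_1^Ne_j$ up to a unit of $\gr K$. The lemma gives $X_1^Ne_j\in\gr\bar R$, which means that $b_1^N\bar m_j\in\m^{N+1}\bar M$. Since $\bar M=\sum_jk\bar m_j+\m\bar M$, this implies (\ref{star}).
\end{pr}

Condition (\ref{star}) involves neither $u$ nor a radius. It therefore passes to representations which are merely congruent to $V$, in the following sense.

Let $K_1\subseteq\bar K$ be a finite extension of $K$ with valuation ring $\ol_1$. Let $V_1$ be an admissible Banach space representation of $G$ over $K_1$, and let $\epsilon>0$. We call $V_1$ {\it $\epsilon$-close to $V$} if there are a lattice $M_1\subseteq V_1'$, an element $a\in\ol_1$ with $|a|=p^{-\epsilon}\ge|\varpi|$, and a surjection of $\ol_1[[G^\circ]]$-modules
\[(\bar M\otimes_k\ol_1/a\ol_1)^t\longrightarrow M_1/aM_1\]
for some $t$. Note that $\epsilon\le1$. The representation $V$ is close to itself, with $a=\varpi$, and closeness is preserved when $G^\circ$ is made smaller.

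Let $W$ be a finite dimensional continuous representation of $G$ over $K_1$. It is automatically locally analytic. The representation $V_1\otimes W$ is admissible, and its analytic vectors are $V_{1,an}\otimes W$ (cf.\ [E1], \S3.6 and Ch.~6). Suppose that $G^\circ$ preserves a lattice in $W$ and acts trivially on it modulo $p$. This can always be arranged by shrinking $G^\circ$. Tensoring $M_1$ with the dual lattice then shows:
\begin{equation}\label{tensor}
V_1\text{ is $\epsilon$-close to }V\quad\Longrightarrow\quad V_1\otimes W\text{ is $\epsilon$-close to }V.
\end{equation}

\begin{prop}\label{roots}
Assume {\rm(\ref{star})}, and let $V_1$ be $\epsilon$-close to $V$. Let $\pi$ be a smooth subquotient of the $H$-representation $V_{1,an}$. If $\epsilon p^j(p-1)>N$, then $h_1^{p^j}$ acts trivially on $\pi^{H_{j+1}}$.
\end{prop}

\begin{pr}
We form all distribution algebras over $K_1$ and take $r:=r_j$. The hypothesis gives $r>p^{-1}$ and $r^N>|a|$. Choose generators $m_1,\dots,m_s$ of $M_1$ over $\ol_1[[H]]$. Give
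\[M_{1,r}:=D_r\otimes_{\ol_1[[H]]}M_1\]
the quotient norm coming from $D_r^s$. By (\ref{star}) and closeness,
\[b_1^Nm_i=\sum_l\nu_{il}m_l\qquad\text{with}\qquad\|\nu_{il}\|_r\le\max(r^{N+1},|a|)<r^N.\]
For $\lambda\in D_r$ we have
\[b_1^N\lambda m_i=(b_1^N\lambda-\lambda b_1^N)m_i+\lambda b_1^Nm_i.\]
Together with (\ref{comm}), this shows that $b_1^N$ has operator norm $<r^N$ on $M_{1,r}$. Since submodules are closed, the same holds on every subquotient of the $D_r$-module $M_{1,r}$, with its induced norm.

The space $\tau:=\pi^{H_{j+1}}$ is $H$-stable and finite dimensional. By Thm.~\ref{ST2}, its dual $\tau'$ is a subquotient of the $D$-module $D\otimes M_1$. Each $h_i$ acts on $\tau'$ with order dividing $p^{j+1}$. It is therefore diagonalizable over $\bar K$, with eigenvalues $\zeta$ satisfying $|\zeta-1|\le r$. So, for any norm on $\tau'$, there is a constant $B$ such that $b_i^t$ has operator norm at most $Br^t$ for all $i$ and $t$. Then $\db^\alpha$ has operator norm at most $B^dr^{|\alpha|}$.

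It follows that the action of $D$ on $\tau'$ extends to $D_r$. Hence $\tau'$ is a quotient of $D_r\otimes_D\tau'$. By flatness, the latter is a subquotient of $M_{1,r}$.

Consequently every eigenvalue $\zeta$ of $h_1$ on $\tau'$ satisfies $|\zeta-1|<r_j$. This forces $\zeta^{p^j}=1$, and so $h_1^{p^j}$ acts trivially on $\tau'$ and on $\tau$.
\end{pr}

\section{Characters of congruence subgroups}

We keep $V$, $G^\circ$ and $M$. Fix a small lattice $\lat$ with $\exp\lat\subseteq G^\circ$, and put $G_n:=\exp(p^n\lat)$. Let $\lat^*\subseteq\g^*$ be the dual lattice. The set $S:=\lat^*\setminus p\lat^*$ is compact. Fix a character $\psi:\Q_p\to\bar K^\times$ with kernel $\Z_p$.

For $c\ge1$ and $n\ge2c$, the Campbell--Hausdorff formula shows that $\exp$ induces an isomorphism of groups
\[p^{n-c}\lat/p^n\lat\simeq G_{n-c}/G_n.\]
The characters of this group are therefore the functions
\[\psi_{n,\eta}(\exp x):=\psi(p^{-n}\eta(x)),\qquad\eta\in\lat^*/p^c\lat^*.\]

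We attach to $V$ the closed cone
\[\C(V):=\{\xi\in\g^*:\ P_u(\xi)=0\text{ for all $u$ of positive order which are bounded on }V\}.\]
It is contained in the set of $\Q_p$-rational points of the associated variety of the annihilator of $V_{an}$ in $U(\g_K)$.

\begin{theo}\label{micro}
Let $\xi\in S\setminus\C(V)$. There are integers $c\ge1$ and $n_0\ge2c$ with the following property. Let $V_1$ be $\epsilon$-close to $V$, let $\pi$ be a smooth subquotient of $V_{1,an}$, and let $n\ge n_0+\log_p(1/\epsilon)$. Then the character $\psi_{n,\xi}$ of $G_{n-c}$ does not occur in $\pi\otimes_{K_1}\bar K$.
\end{theo}

\begin{pr}
Choose a bounded element $u$ of order $m\ge1$ with $P_u(\xi)=1$. Choose a basis $y_1,\dots,y_d$ of $\lat$ with $\xi(y_1)=1$ and $\xi(y_i)=0$ for $i>1$. Then
\[P_u=y_1^m+\sum_{|\alpha|=m,\ \alpha_1<m}c_\alpha y^\alpha.\]
Take $s\ge0$ such that $|p^sc_\alpha|<1$ for all $\alpha$. Let $\h$ be the lattice with basis
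\[x_1:=p^{2s}y_1,\qquad x_i:=p^sy_i\quad(i>1).\]
We have $p^{2s}\lat\subseteq\h\subseteq p^s\lat$, so $[\h,\h]\subseteq p^{2s+2}\lat\subseteq p^2\h$. Thus $\h$ is small. The leading term of $p^{2sm}u$ is
\[x_1^m+\sum_{|\alpha|=m,\ \alpha_1<m}p^{s(m-\alpha_1)}c_\alpha x^\alpha.\]
So Prop.~\ref{modp} applies, and (\ref{star}) holds for $H=\exp\h$ and some $N$. Put
\[c:=s+1,\qquad n_0:=2s+2+\lceil\log_pN\rceil.\]

Let $n\ge n_0+\log_p(1/\epsilon)$ and $j:=n-2s-1$. Then $\epsilon p^j(p-1)>N$, and $H_j\subseteq G_{j+s}=G_{n-c}$. For $t_i\in\Z_p$ we have
\[\psi_{n,\xi}\Big(\exp\big(p^j\textstyle\sum_it_ix_i\big)\Big)=\psi(t_1/p).\]
A nonzero vector on which $G_{n-c}$ acts through $\psi_{n,\xi}$ would therefore be fixed by $H_{j+1}$ but not by $h_1^{p^j}$. Prop.~\ref{roots} excludes this.
\end{pr}

Call $\xi\in\g^*$ {\it unstable} if the closure of its coadjoint $G$-orbit contains $0$. The next theorem is the first place where the whole group $G$ is used.

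\begin{theo}\label{depth}
Suppose that every element of $\C(V)$ is unstable. There is a constant $C$ with the following property. Let $V_1$ be $\epsilon$-close to $V$, let $\pi$ be a smooth subquotient of $V_{1,an}$, and let $n\ge C+\log_p(1/\epsilon)$. Then every nonzero subquotient of the smooth representation $\pi\otimes_{K_1}\bar K$ has a nonzero $G_n$-fixed vector.

In particular, $\pi$ and $\pi\otimes_{K_1}\bar K$ have length at most $\dim\pi^{G_n}<\infty$.
\end{theo}

\begin{pr}
We attach integers $c_\xi\ge1$ and $n_\xi\ge2c_\xi$ to each $\xi\in S$. If $\xi\notin\C(V)$, we take those of Thm.~\ref{micro}.

If $\xi\in\C(V)$, choose $g\in G$ with $\xi\circ\Ad(g^{-1})\in p\lat^*$. Choose $c_\xi\ge1$ with $\Ad(g^{-1})\lat\subseteq p^{1-c_\xi}\lat$. Choose $n_\xi\ge2c_\xi$ so large that
\[g^{-1}\exp(x)g=\exp(\Ad(g^{-1})x)\qquad\text{for all }x\in p^{n_\xi-1}\lat.\]
Let $n\ge n_\xi$, and let $v$ be a vector in a $G$-representation on which $G_{n-c_\xi}$ acts through $\psi_{n,\xi}$. For $x\in p^{n-1}\lat$ we have $\Ad(g^{-1})x\in p^{n-c_\xi}\lat$, and so
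\begin{equation}\label{contract}
\exp(x)\,gv=\psi\big(p^{-n}\xi(\Ad(g^{-1})x)\big)\,gv=gv.
\end{equation}
Thus $gv$ is fixed by $G_{n-1}$.

By compactness there is a finite set $\Xi\subseteq S$ such that the cosets $\xi+p^{c_\xi}\lat^*$, for $\xi\in\Xi$, cover $S$. Let $c$ be the maximum of the $c_\xi$ and $C$ the maximum of the $n_\xi$, both taken over $\Xi$. Then $C\ge2c$.

Let $\pi_1$ be a nonzero subquotient of $\pi\otimes\bar K$, and let $n\ge0$ be minimal with $\pi_1^{G_n}\ne0$. We claim that $n<C+\log_p(1/\epsilon)$. Suppose not. The finite abelian group $G_{n-c}/G_n$ has an eigenvector $v\in\pi_1^{G_n}$, say with character $\psi_{n,\eta}$. By minimality $v$ is not fixed by $G_{n-1}$, so $\eta\in S$. Hence $\eta\in\xi+p^{c_\xi}\lat^*$ for some $\xi\in\Xi$, and $G_{n-c_\xi}$ acts on $v$ through $\psi_{n,\xi}$.

Smooth representations of compact groups are semisimple in characteristic zero, so this character also occurs in $\pi\otimes\bar K$. By Thm.~\ref{micro} we must have $\xi\in\C(V)$. But then (\ref{contract}) gives a nonzero $G_{n-1}$-fixed vector in $\pi_1$, contradicting minimality. This proves the claim.

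The bound on the length follows because taking $G_n$-invariants is exact. It is finite by Thm.~\ref{ST2}(ii).
\end{pr}

\section{Reductive groups}

From now on $\GG$ is a connected reductive group over a finite extension $L/\Q_p$, and $G=\GG(L)$. Let $\GG^{sc}$ be the simply connected cover of the derived group.

For an embedding $\sigma:L\to K$, the Lie algebra $\g_\sigma=K\otimes_{L,\sigma}\g$ is a direct factor of $\g_K$. We call an admissible Banach space representation $V$ {\it $\sigma$-finite} if the centre of $U(\g_\sigma)$ acts on $V_{an}$ through a finite dimensional algebra.

One embedding is enough for our purposes because the cone $\C(V)$ consists of rational points.

\begin{lem}\label{null}
If $V$ is $\sigma$-finite, then every element of $\C(V)$ is unstable, already for the action of $\GG^{sc}(L)$.
\end{lem}

\begin{pr}
Let $\xi\in\C(V)$, and write $\xi={\rm Tr}_{L/\Q_p}\circ\xi_L$ with $\xi_L\in\Hom_L(\g,L)$. The $K$-linear extension of $\xi$ restricts on $\g_\sigma$ to the base change of $\xi_L$ along $\sigma$.

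Let $P$ be a homogeneous $\GG$-invariant of positive degree in the symmetric algebra of $\g$ over $L$. Symmetrization gives a central element $z\in U(\g_\sigma)$ with leading term $P$. By hypothesis there is a monic polynomial $f$ of positive degree such that $u:=f(z)$ annihilates $V_{an}$. Hence
\[0=P_u(\xi)=\sigma(P(\xi_L))^{\deg f}.\]
So all homogeneous invariants of positive degree vanish at $\xi_L$. This means that $0$ lies in the Zariski closure of the orbit of $\xi_L$ under $\GG$, or equivalently under $\GG^{sc}$. By Kempf's rational form of the Hilbert--Mumford criterion ([Ke], Cor.~4.3), there is a cocharacter $\mu$ of $\GG^{sc}$, defined over $L$, with $\lim_{t\to0}\mu(t)\xi_L=0$.
\end{pr}

\begin{theo}\label{main}
Let $V$ be $\sigma$-finite for one embedding $\sigma$. Let $W$ be a finite dimensional continuous representation of $G$, and let $\Pi$ be a subquotient of $V_{an}\otimes W$.

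{\rm (i)} For every $i$, the smooth representation $H^i(\g,\Pi)$ has finite length.

{\rm (ii)} Suppose that $U(\g_K)$ acts on $\Pi$ through a finite dimensional algebra. Then chains of subspaces of $\Pi$ that are stable under $G$ and $\g$ have bounded length. In particular, $\Pi$ has finite length.
\end{theo}

\begin{pr}
(i) The standard complex $\Pi\otimes_{\Q_p}\bigwedge^\bullet\g^*$ is a complex of admissible locally analytic representations. Its cohomology is killed by $\g$ (cf.\ [Sch], \S6). So $H^i(\g,\Pi)$ is a smooth subquotient of the analytic vectors of $V\otimes W\otimes\bigwedge^i\g^*$. For $G^\circ$ small enough, this Banach space representation is close to $V$, by (\ref{tensor}). Now apply Lem.~\ref{null} and Thm.~\ref{depth}.

(ii) Let $A$ be the image of $U(\g_K)$ in the endomorphisms of $\Pi$. We view $A$ as a $\g$-module by left multiplication. The action of $[\g,\g]$ on $A$ integrates to $\GG^{sc}(L)$. The action of the centre of $\g$ integrates to a sufficiently small compact open subgroup $Z$ of the centre of $G$. Thus $A$ is a finite dimensional continuous representation of
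\[\tilde G:=\GG^{sc}(L)\times Z.\]
The map $\tilde G\to G$ is a local isomorphism. Hence $V$ is an admissible representation of $\tilde G$, with the same analytic vectors and the same cone $\C(V)$. By Lem.~\ref{null}, Thm.~\ref{depth} applies to $\tilde G$.

Consider
\[\pi:=\Hom_\g(A,\Pi)=(\Pi\otimes A')^\g.\]
It is a smooth subquotient of the $\tilde G$-representation $(V\otimes W\otimes A')_{an}$. By (\ref{tensor}) and Thm.~\ref{depth}, it has finite length.

Let $\Pi_1\subseteq\Pi$ be stable under $G$ and $\g$. Then $\Hom_\g(A,\Pi_1)$ is a $\tilde G$-subrepresentation of $\pi$, and evaluation at $1\in A$ maps it bijectively onto $\Pi_1$. So a strict chain of such subspaces $\Pi_1$ gives a strict chain of subrepresentations of $\pi$.
\end{pr}

Part (i) with $\Pi=V_{an}\otimes W$ is the second statement of the introduction. The higher locally $L$-analytic vectors $R^iF_L(V)$ of [Sch] are also subquotients of a representation $V_{an}\otimes W$, so both parts apply to them. We now deduce the first statement of the introduction.

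\begin{theo}\label{HC}
Let $V$ be an admissible Banach space representation of $G$. Suppose that the centre of $U(\g_K)$ acts on $V_{an}$ through a finite dimensional algebra. Then $V_{fin}$ has finite length as a $K[G]$-module. In particular, the locally algebraic vectors of $V$ have finite length. If $G$ is compact modulo its centre, then $V_{fin}$ is finite dimensional.
\end{theo}

\begin{pr}
By Weil restriction we may assume $L=\Q_p$. Then $V$ is $\sigma$-finite for the unique $\sigma$. Finite dimensional continuous representations of $p$-adic Lie groups are locally analytic. Hence $V_{fin}$ lies in $V_{an}$ and is a union of finite dimensional $\g$-modules. For the same reason, every $G$-stable subspace of $V_{fin}$ is $\g$-stable.

Write $\g_K=\mathfrak z\oplus\mathfrak s$ with $\mathfrak z$ central and $\mathfrak s$ semisimple. By hypothesis $U(\mathfrak z)$ acts on $V_{fin}$ through a finite dimensional algebra. As an $\mathfrak s$-module, $V_{fin}$ is a sum of finite dimensional simple modules. Only finitely many isomorphism classes occur, since over $\bar K$ such modules are determined by their infinitesimal characters. So $U(\g_K)$ acts on $V_{fin}$ through a finite dimensional algebra. The same then holds on the closure $\Pi$ of $V_{fin}$ in $V_{an}$, and Thm.~\ref{main}(ii) applies.

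If $G$ is compact modulo its centre, the group $\tilde G$ in the preceding proof is compact. The smooth representation $\pi$ of that proof has finite length, so it is finite dimensional. As a vector space it is isomorphic to $\Pi$.
\end{pr}

\begin{cor}
Let $\beta$ be $[L:\Q_p]$ times the dimension of the flag variety of $\GG$. In the situation of Thm.~\ref{main},
\[\dim_KH^i(\g,\Pi)^{G_n}=O(p^{n\beta})\qquad\text{as }n\to\infty.\]
\end{cor}

\begin{pr}
By Thm.~\ref{depth} the length stays finite over $\bar K$, which we identify with $\mathbb C$. Let $\pi$ be an irreducible admissible complex representation of $G$. The local character expansion [HC] gives, for large $n$,
\[\dim\pi^{G_n}=\sum_{\mathcal O}c_{\mathcal O}\,\mu_{\mathcal O}(p^{-n}\lat^*).\]
Here $\mathcal O$ runs through the nilpotent orbits in $\g^*$, and $\mu_{\mathcal O}$ is the invariant measure on $\mathcal O$. Dilation by $p^{-2}$ multiplies $\mu_{\mathcal O}$ by $p^{\dim_{\Q_p}\mathcal O}$, and $\dim_{\Q_p}\mathcal O\le2\beta$.
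\end{pr}

\noindent Remarks:

1. It is essential that the condition on the centre holds on the analytic vectors of a Banach space. Let $\Gamma\subseteq G=PGL_2(\Q_p)$ be a cocompact lattice. The locally constant functions on $\Gamma\backslash G$ form an admissible locally analytic representation with an infinitesimal character. It has infinite length, because its $G_n$-invariants grow like $p^{3n}$.

2. The instability condition in Thm.~\ref{depth} cannot be dropped. The continuous functions on $\mathbb P^1(\Q_p)$ have an infinitesimal character, but their smooth vectors have infinite length under $GL_2(\Z_p)$. The Lie algebra of this group has nonzero rational nilpotent elements, and the group cannot contract them. For the units of a division algebra there are no such elements. This accounts for the different behaviour of these two groups, which is discussed in the introduction of [DPS1].

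3. Completed cohomology is an admissible Banach space representation ([E2]). Suppose that a closed subrepresentation of it contains infinitely many inequivalent irreducible locally algebraic representations of one weight. By Thm.~\ref{main} it is not $\sigma$-finite for any $\sigma$. So variation of the level at $p$ forces variation of the weight at every embedding. No Galois representations are needed for this.

\section{Depth in families}

As an application we make the bound on the depth uniform. An {\it algebraic} representation will mean one of the Weil restriction of $\GG$ to $\Q_p$. We fix a $\sigma$-finite representation $V$, together with $G^\circ$, $M$ and the groups $G_n$.

\begin{theo}\label{uniform}
There is a constant $C$ with the following property. Let $V_1$ be $\epsilon$-close to $V$. Let $\pi\otimes W$ be a nonzero subquotient of $V_{1,an}$, with $\pi$ smooth and $W$ algebraic. Then
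\[\pi^{G_n}\ne0\qquad\text{for all }n\ge C+\log_p(1/\epsilon).\]
The constant $C$ is independent of $\epsilon$, $K_1$, $V_1$ and $W$.
\end{theo}

\begin{pr}
Embed the Weil restriction of $\GG$ in some $GL_l$ over $\Q_p$. We may assume $G^\circ\subseteq1+pM_l(\Z_p)$. Indeed, shrinking $G^\circ$ preserves closeness, and replacing $\lat$ by $p^t\lat$ only shifts the index $n$.

Every algebraic representation is a subquotient of a sum of tensor products of the standard representation and its dual. It therefore has a $G^\circ$-stable lattice on which $G^\circ$ acts trivially modulo $p$. By (\ref{tensor}), $V_1\otimes W'$ is $\epsilon$-close to $V$.

The space $(\pi\otimes W\otimes W')^\g$ is a smooth subquotient of $(V_1\otimes W')_{an}$, and it contains $\pi$. Lem.~\ref{null} and Thm.~\ref{depth} now give the result.
\end{pr}

Let $R$ be a complete local noetherian $\ol$-algebra with maximal ideal $\m_R$ and residue field $k$. Let $\mathbb M$ be a finitely generated $R[[G^\circ]]$-module on which the action of $G^\circ$ extends to an action of $G$ by continuous $R$-linear operators. A local homomorphism $x:R\to\ol_1$ of $\ol$-algebras defines an admissible Banach space representation $V_x$ with dual $K_1\otimes_{R,x}\mathbb M$. Put
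\[|x|:=\max_{f\in\m_R}|x(f)|<1.\]

\begin{cor}
Suppose that $\mathbb M$ is flat over $R$, and that $V_{x_0}$ is $\sigma$-finite for one point $x_0:R\to\ol$. For every $\theta<1$ there is an $n$ with the following property. If $|x|\le\theta$, and $\pi\otimes W$ is a nonzero subquotient of $V_{x,an}$ with $\pi$ smooth and $W$ algebraic, then $\pi^{G_n}\ne0$.
\end{cor}

\begin{pr}
By flatness, $M:=\ol\otimes_{R,x_0}\mathbb M$ is a lattice in $V_{x_0}'$, with $\bar M=\mathbb M/\m_R\mathbb M$. Given $x$, let $a$ generate the ideal $x(\m_R)\ol_1$, and let $M_1$ be the image of $\ol_1\otimes_{R,x}\mathbb M$ in $V_x'$. Then $M_1/aM_1$ is a quotient of $\bar M\otimes_k\ol_1/a\ol_1$. So $V_x$ is $\epsilon$-close to $V_{x_0}$, where $p^{-\epsilon}=|x|\le\theta$. Apply Thm.~\ref{uniform}.
\end{pr}

Thus the depth is bounded on every affinoid in the generic fibre of $R$, uniformly in the weight. This may be compared with the local constancy of the inertial type in families of de Rham representations ([BC]).

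\medskip
\noindent Remark: The term $\log_p(1/\epsilon)$ in Thm.~\ref{uniform} is optimal. Let $G=GL_2(\Q_p)$, and let $\chi$ be a character of $\Q_p^\times$ of order $p^j$ with $\chi(p)=1$. The continuous principal series induced from $\chi\otimes\chi^{-1}$ is $\epsilon$-close to the one induced from the trivial character, with $1/\epsilon=p^{j-1}(p-1)$. It has a nonzero vector fixed by $1+p^nM_2(\Z_p)$ only if $\chi$ is trivial on $1+p^n\Z_p$. This requires $n>j$.

\end{document}
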